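# Extractors for Decision Forest Sources of Subpolynomial Entropy, with Applications to AC⁰, Local Sources, and Sampling

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct explicit and unconditional extractors for $n$-bit sources in which every bit is computed from a hidden uniform seed by a decision tree of depth $d$. They require min-entropy
$$k=\exp\Big(O\big((\log n)^{1/3}\,(\log(d\log n))^{2/3}\big)\Big)$$
and have error $k^{-\Omega(1)}$. The seed may have any length. This has the following consequences.

- We extract from sources sampled by $\mathsf{AC}^0$ circuits at min-entropy $\exp((\log n)^{1/3+o(1)})$. Earlier unconditional constructions, from that of Viola (SICOMP 2014) to that of Chandrasekaran, Goodman and Zuckerman (2026), require min-entropy polynomial in $n$.
- We extract from local sources at min-entropy $n^{o(1)}$, for every locality $n^{o(1)}$.
- We give an explicit Boolean function for which $\mathsf{AC}^0$ cannot generate correctly labelled examples from any distribution of min-entropy $\exp((\log n)^{1/3+o(1)})$.

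The proof combines a structural lemma for decision forests with a family of polynomials ordered by two different measures of hardness.

## 1 Introduction

No deterministic procedure extracts an unbiased bit from every source of high min-entropy. Trevisan and Vadhan [TV00] proposed restricting attention to sources produced by an efficient process. For general circuits this needs hardness assumptions (see [BCGSZ26] for recent results). De and Watson [DW12] and Viola [Vio14] showed that no assumption is needed when the process is shallow: they constructed extractors for *local* sources, and Viola also did so for $\mathsf{AC}^0$ sources.

A random function extracts from polynomial-size $\mathsf{AC}^0$ sources at min-entropy $O(\log n)$, but explicit constructions have remained far from this bound. Those of [DW12, Vio14, Li16] need min-entropy at least $\sqrt n$. Alrabiah, Chattopadhyay, Goodman, Li and Ribeiro [ACGLR22] proved that black-box reductions to affine extractors cannot do better, and left explicit extraction at lower entropy as an open problem.

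Recently, Chandrasekaran, Goodman and Zuckerman [CGZ26] obtained improved extractors for $\mathsf{NC}^0$ and $\mathsf{AC}^0$ sources through a reduction to $2$-local sources. At locality $d$, their reduction turns min-entropy $k$ into roughly $k^{3/2}/(4^d\sqrt n)$, so it applies above $n^{1/3}$. We show that polynomial entropy is unnecessary.

### 1.1 Decision forest sources

A *depth-$d$ forest* is a map $F=(F_1,\dots,F_n)\colon\{0,1\}^\nu\to\{0,1\}^n$ in which each $F_i$ is computed by a decision tree of depth at most $d$. Its output on a uniform seed is a *depth-$d$ source*.

Every $d$-local source, in which each bit depends on $d$ fixed seed bits, is a depth-$d$ source. By the switching lemma, $\mathsf{AC}^0$ sources are close to mixtures of sources of depth $O(\log n)$. At that depth a loss of $2^{\Omega(d)}$ in entropy is already polynomial in $n$, so the dependence on $d$ is the central issue.

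### 1.2 Main result

**Theorem 1** (Theorem 5.1, informally stated). *There is a polynomial-time extractor for depth-$d$ sources of min-entropy*
$$k\ge\exp\Big(C(\log n)^{1/3}(\log(d\log n))^{2/3}\Big),$$
*with error $k^{-\Omega(1)}$, where $C$ is an absolute constant.*

The extractor can output any fixed power of $d\log n$ bits, at the cost of a larger $C$. The gain over earlier work is in the entropy requirement. At high entropy, earlier extractors have smaller error and longer output.

### 1.3 Applications

**Constant-depth circuits.** Our main application is to $\mathsf{AC}^0$.

**Theorem 2** (Corollary 6.1, informally stated). *There is a polynomial-time extractor for sources of min-entropy $\exp(O((\log n)^{1/3}(\log\log n)^{2/3}))$ sampled by constant-depth circuits of quasipolynomial size.*

**Local sources.** Theorem 1 remains nontrivial far beyond logarithmic locality. In particular, it covers bounded fan-in circuits of depth $o(\log n)$.

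**Theorem 3** (Corollary 6.2, informally stated). *For every $d=n^{o(1)}$, there is a polynomial-time extractor for $d$-local sources of min-entropy $n^{o(1)}$.*

**Generating labelled examples.** A circuit may be able to sample pairs $(x,f(x))$ without being able to compute $f$, as happens for parity. Extractors rule this out [Vio14], even if the circuit chooses the distribution of $x$. For min-entropy $n^{\varepsilon}$, non-explicit low-degree polynomials with this property were given in [ACGLR22].

**Theorem 4** (Corollary 6.3, informally stated). *There is a polynomial-time function $f$ such that, whenever $(X,b)$ is sampled in $\mathsf{AC}^0$ and $X$ has min-entropy as in Theorem 2, $\Pr[b=f(X)]\le 1/2+o(1)$.*

### 1.4 Discussion and open questions

We do not reach the polylogarithmic regime. The exponent $1/3$ comes from ordering the parts of our extractor by two measures of hardness, and we do not know of a third.

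**Open question 1.** Are there explicit extractors for depth-$d$ sources of min-entropy $\mathrm{poly}(d,\log n)$?

Our error is limited by the resilient function and by the structural lemma.

**Open question 2.** Can Theorem 1 be obtained with error $n^{-\omega(1)}$?

### Organisation

Section 2 describes the ideas of the proof, and Section 3 lists the known results that we use. Section 4 develops three technical lemmas. Section 5 proves Theorem 1, and Section 6 derives the applications. Appendix A contains two proofs that follow known arguments.

## 2 Technical overview

**The setting.** Think of $d$ as polylogarithmic, and let $G$ be a small power of the entropy $k$. At first we allow the extractor a random hash function. We remove it in Section 2.4.

### 2.1 Sampling a daisy

Suppose that almost every non-constant bit of the source is a *literal*, meaning a seed bit or its negation, and that no seed bit accounts for many of them. Hash the $n$ coordinates into buckets and take the parity of each bucket. If the buckets have the right density, the non-constant bits they capture are literals on distinct variables. The parities are then uniform and independent, and we call their sequence a *tape*.

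We call such a source a *daisy*. Setting aside a kernel of variables, so that the remaining petals overlap little and can be sampled, is the daisy method of [FLV15, GL21, DGL21]. Here we need almost all petals to be single variables. We show that one random restriction, followed by fixing a kernel, achieves this at a cost only linear in $d$.

### 2.2 The challenge of the unknown scale

The right density depends on the number of non-constant bits, which may be anywhere between $k^{\Omega(1)}$ and $n$. One density serves a range of ratio $G$. We must therefore try $L\approx\log n/\log G$ *scales* and add up the results.

Scales that are too sparse capture only literals, and these can be handled directly. A scale that is too dense captures many other bits. All we know about its tape is that the entries are polynomials of degree at most $d$ over $\mathbb F_2$, so its contribution could cancel that of the right scale.

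### 2.3 Two measures of hardness

We apply a harder function at each sparser scale. Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola [CHLLTV26] proved exponentially small correlation bounds against polynomials of large degree. Li [Li26] showed that a sum of $\kappa$ disjoint copies of a suitable degree-$\Delta$ polynomial on $\mathrm{poly}(\Delta)$ variables has correlation $2^{-\Omega(\kappa)}$ with all polynomials of degree below $\Delta$.

Such a sum can defeat a denser scale in two ways.

- **By degree.** If the denser scale uses a much smaller $\Delta$, its contribution is a low-degree polynomial.
- **By length.** If it uses the same $\Delta$ and a much smaller $\kappa$, its contribution is determined by a few low-degree polynomials, on whose values we can condition.

Either measure alone costs a polylogarithmic factor per scale, or $(\log n)^{O(L)}$ in total. Instead, we place the scales lexicographically on a $\sqrt L\times\sqrt L$ grid of pairs $(\Delta,\kappa)$, which costs $(\log n)^{O(\sqrt L)}$. Equating this cost with $G$ gives the exponent $1/3$. Two measures of hardness were combined in a related way by Lin, Pass and Soni [LPS17], for non-malleable commitments.

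### 2.4 Removing the hash function

We follow the framework of Chattopadhyay and Zuckerman [CZ19]. We compute a bit for every hash function, show that most of these bits are almost $t$-wise independent, and apply a resilient function.

Two hash functions may give the same tape, so their outputs must be decorrelated. Each computation therefore chases pointers through its tape to decide where to evaluate its hard function. Its name determines the rounds in which it reads many bits. When it reads many bits while the others read few, it moves to a location that they cannot predict, and it stays ahead from then on. This is a query-model version of the flip-flop and advice techniques of Cohen [Coh15] and of Chattopadhyay, Goyal and Li [CGL16]. The schedule is a Kautz–Singleton cover-free family [KS64].

## 3 Preliminaries

Logarithms are to base two. Unless stated otherwise, polynomials are over $\mathbb F_2$. A decision tree of depth $d$ computes a polynomial of degree at most $d$. The *bias* of a random bit $Y$ is $|\mathbb E(-1)^Y|$.

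**Entropy and extractors.** Let $\mathrm{cp}(X)=\sum_x\Pr[X=x]^2$ and $H_2(X)=-\log\mathrm{cp}(X)$. This is at least the min-entropy of $X$. A function $\mathsf{Ext}$ is an *extractor with error $\varepsilon$* for a class of sources if $\mathsf{Ext}(X)$ is $\varepsilon$-close to uniform, in statistical distance, for every $X$ in the class. We identify a map $F$ with the source it samples.

**Restrictions.** A *$p$-random restriction* $\rho$ independently leaves each variable *live* with probability $p$, and otherwise fixes it to a uniform bit. The source $F$ is the mixture of the sources $F|_\rho$. Restrictions preserve entropy by a hypercontractive argument, as in [Vio14]. We give the proof in Appendix A.

**Lemma 3.1.** *Let $F\colon\{0,1\}^\nu\to\{0,1\}^n$ satisfy $H_2(F)\ge k$, and let $\rho$ be $p$-random. Then $H_2(F|_\rho)\ge pk/4$, except with probability $2^{-pk/4}$.*

The next statement is the usual layer-by-layer consequence of the switching lemma.

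**Theorem 3.2** ([Hås86]; see [O'D14, Chapter 4]). *Apply a $(10d)^{-D}$-random restriction to an AND/OR/NOT circuit of size $M$ and depth $D$. Except with probability $M2^{-d}$, every gate becomes computable by a decision tree of depth at most $d$.*

**Bounded independence.**

**Theorem 3.3** ([AGM03]). *If every nonempty sum of at most $t$ among $N$ random bits has bias at most $\varepsilon$, then the bits are $N^t\varepsilon$-close to a $t$-wise independent distribution.*

**Theorem 3.4** ([Bra10]). *For circuits of fixed depth and size $M$, there is $t=\log^{O(1)}(M/\varepsilon)$ such that every $t$-wise independent distribution gives the same acceptance probability as the uniform distribution, up to $\varepsilon$.*

**Resilient functions.**

**Theorem 3.5** ([Mek17]). *Given $N_0$, one can construct in time $\mathrm{poly}(N_0)$ a monotone depth-three circuit $\mathsf{Res}\colon\{0,1\}^N\to\{0,1\}$, with $N\ge N_0$, that has the following properties.*

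1. *On a uniform input, $\Pr[\mathsf{Res}=1]\in[1/4,3/4]$.*
2. *For every $Q\subseteq[N]$, a uniform assignment to the bits outside $Q$ leaves $\mathsf{Res}$ undetermined with probability $O(|Q|\log^2N/N)$.*

## 4 Technical lemmas

Section 4.1 decomposes forests into daisies. Section 4.2 analyses pointer chasing, and Section 4.3 provides the hard polynomials.

### 4.1 The daisy lemma

**Definition 4.1** (Daisy). Let $0<\gamma<1$, and let $S$ be the set of non-constant outputs of a forest. The forest is a *$\gamma$-daisy* if

- $S\ne\varnothing$;
- at most $\gamma|S|$ outputs in $S$ are not literals; and
- for every variable $v$, at most $\gamma|S|$ outputs are literals on $v$.

A $\gamma$-daisy has at least one literal, so $|S|\ge1/\gamma$.

**Lemma 4.2** (Daisy lemma). *Let $n\ge2$ and $0<\gamma,\varepsilon<1$. Let $F$ be a depth-$d$ forest with $n$ outputs and*
$$H_2(F)\ge\frac{2^{12}\,d\log n}{\gamma^2\varepsilon}.$$
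*Then $F$ is a mixture of depth-$d$ sources in which $\gamma$-daisies have total weight at least $1-\varepsilon-1/n$.*

*Proof.* Let $\rho$ be $p$-random, with $p=\gamma\varepsilon/(64d)$. For a live variable $v$, let $\Gamma_v(\rho)$ be the set of $i$ such that the function $F_i|_\rho$ depends on $v$. Call $v$ *relevant* if this set is nonempty, and let $R(\rho)$ be the number of relevant variables.

Give each triple $(\rho,v,i)$ with $i\in\Gamma_v(\rho)$ the weight
$$w(\rho,v,i)=\frac1{R(\rho)\,|\Gamma_v(\rho)|}.$$
For each $\rho$, the weights sum to at most $1$. Call a triple *bad* if $F_i|_\rho$ is not a literal, and let $\Psi(\rho)$ be the total weight of the bad triples at $\rho$. Thus $\Psi(\rho)$ is the average, over relevant $v$, of the fraction of non-literals in $\Gamma_v(\rho)$.

*Bounding $\Psi$.* Fix a depth-$d$ tree for each $F_i$. A triple defines two *runs* of the $i$-th tree, one for each value of $v$. A run answers fixed variables according to $\rho$, and stops at a leaf or at the first live variable other than $v$.

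If both runs reach leaves, then $F_i|_\rho$ is a function of $v$ alone, and hence a literal. So for a bad triple, some run stops at a live variable $v'\ne v$. Choose a value of $v'$ under which $F_i|_\rho$ still depends on $v$, and let $\rho'$ extend $\rho$ by this value. The map $(\rho,v,i)\mapsto(\rho',v,i)$ has three properties.

- It is at most $2d$-to-one. Indeed, $v'$ is queried in one of the two runs of $(\rho',v,i)$, and freeing $v'$ recovers $\rho$.
- It does not decrease the weight, since $R(\rho')\le R(\rho)$ and $\Gamma_v(\rho')\subseteq\Gamma_v(\rho)$.
- It satisfies $\Pr[\rho]=\frac{2p}{1-p}\Pr[\rho']$.

Hence $\mathbb E\Psi\le 2d\cdot\frac{2p}{1-p}\le 8pd=\gamma\varepsilon/8$.

By Markov's inequality and Lemma 3.1, except with probability $\varepsilon+1/n$ we have
$$\Psi(\rho)\le\gamma/8\qquad\text{and}\qquad R(\rho)\ge H_2(F|_\rho)\ge 16\log n/\gamma .$$
Fix such a $\rho$.

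*Fixing the kernel.* For at least half of the relevant variables $v$, at most a $\gamma/4$ fraction of $\Gamma_v(\rho)$ are non-literals. Group these variables by $\lfloor\log|\Gamma_v(\rho)|\rfloor$. There are at most $2\log n$ groups. So there are a group $Z$ and a number $a$ such that $|Z|\ge4/\gamma$ and $a\le|\Gamma_v(\rho)|<2a$ for all $v\in Z$.

The kernel consists of all live variables outside $Z$. We claim that every assignment to it leaves a $\gamma$-daisy. Let $S$ be the resulting set of non-constant outputs.

Each $v\in Z$ keeps at least $a/2$ literals, so $|S|\ge|Z|a/2$. A non-literal in $S$ was already a non-literal in $\Gamma_v(\rho)$ for some $v\in Z$. There are therefore at most $|Z|\cdot 2a\cdot\gamma/4\le\gamma|S|$ of them. Finally, each variable has fewer than $2a\le4|S|/|Z|\le\gamma|S|$ literals. ∎

### 4.2 Pointer chasing

Fix powers of two $\tau\ge64$ and $J\ge2$ with $\log J\le\tau$. Let $B=\tau^4$, and identify the rounds $1,\dots,B$ with the pairs $(\alpha,\beta)\in\mathbb F_{\tau^2}\times\mathbb F_{\tau^2}$.

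A *tape with slot length $\ell$* consists of $B+1$ regions, each divided into $J$ *slots*. In regions $1,\dots,B$, a slot consists of $\tau^8$ *cells* of $\tau^2\log J$ bits each. In region $B+1$, a slot consists of $\ell$ bits.

A *pointer* is a string of $\tau^2\log J$ bits, viewed as $\tau^2$ indices in $[J]$. It *selects* the set of slots with these indices, ignoring repetitions.

**Definition 4.3** (Reader). A *reader* has a *name* $\varphi$, which is a polynomial of degree less than $\tau$ over $\mathbb F_{\tau^2}$. Round $(\alpha,\beta)$ is *long* for this reader if $\varphi(\alpha)=\beta$, and *short* otherwise. Starting from the all-zero pointer $\pi_1$, it proceeds as follows.

1. In round $r\le B$, it visits the slots of region $r$ selected by $\pi_r$. It reads all their cells if the round is long, and only the first cell of each if the round is short. It sets $\pi_{r+1}$ to the XOR of the cells read.
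2. In round $B+1$, it reads the slots of region $B+1$ selected by $\pi_{B+1}$. These are its *final slots*.

A short round reads at most $\tau^5$ bits, and the first $B$ rounds together read at most $\tau^{17}$ bits.

**Lemma 4.4.** *Let one reader, the leader, have a uniform tape $z$. Consider fewer than $\tau$ further readers, the followers, with arbitrary slot lengths. Assume that*

- *every follower's name differs from the leader's;*
- *every bit of a follower's tape is a function of a fixed set of at most $\tau$ coordinates of $z$; and*
- *every follower reads at most $J/(2\tau^2)$ bits.*

*Then there is a partition of the values of $z$ into subcubes such that, except with probability $\tau^42^{-\tau^2}$, the subcube containing $z$ has the following properties. The leader's pointers are constant on it, its free coordinates form one final slot of the leader, and everything that the followers read is constant on it.*

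*Proof.* Let $\varphi$ be the leader's name. Each follower's name agrees with $\varphi$ at fewer than $\tau$ points, so at some point $\alpha$ they all differ from it. The round $r^*=(\alpha,\varphi(\alpha))$ is long for the leader and short for every follower.

Let $U_r$ be the set of coordinates of $z$ underlying the bits that the followers read in rounds $1,\dots,r$, with $U_0=\varnothing$. Then $|U_r|\le J/2$. The set $U_{r+1}$ is determined by the values of $z$ on $U_r$. We can therefore *reveal* $U_r$ by querying $U_1,U_2,\dots,U_r$ in turn, and the unrevealed coordinates remain uniform and independent.

Put $e(r)=r-1$ for $r\le r^*$, and $e(r)=r$ for $r>r^*$. Let $E_r$ be the event that the leader's pointer $\pi_r$ selects a slot of region $r$ that is disjoint from $U_{e(r)}$. The event $E_1$ always holds. We show that for $r\le B$,
$$\Pr[E_r\wedge\neg E_{r+1}]\le2^{-\tau^2}.\tag{4.1}$$

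Let $e=e(r+1)-1$. Reveal $U_e$ and regions $1,\dots,r-1$ of $z$. This determines $\pi_r$, the event $E_r$, and the set $U_{e(r+1)}$. If $E_r$ holds, then in round $r$ the leader reads a cell disjoint from $U_e$:

- If $r\ne r^*$, then $e=e(r)$, so the first cell of the slot given by $E_r$ will do.
- If $r=r^*$, then $e=r$, and the slot given by $E_r$ avoids $U_{r-1}$. The round is short for the followers, so $|U_r\setminus U_{r-1}|\le\tau\cdot\tau^5\cdot\tau<\tau^8$. The leader reads all $\tau^8$ cells of the slot, so one of them avoids $U_r$.

This cell is unrevealed, so $\pi_{r+1}$ is uniform given the revealed values. At most half of the slots of region $r+1$ meet $U_{e(r+1)}$. This proves (4.1).

Thus $E_{B+1}$ fails with probability at most $\tau^42^{-\tau^2}$. To define the partition, reveal $U_B$ and regions $1,\dots,B$. This determines $U_{B+1}$ and all of the leader's pointers. If $E_{B+1}$ holds, take the first final slot disjoint from $U_{B+1}$ and reveal every coordinate outside it. Otherwise, reveal everything. ∎

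### 4.3 Hard polynomials

Let $f_0(x)=x$. On twelve disjoint blocks of variables, define
$$f_{i+1}=\sum_{a=1}^6f_i\big(x^{(2a-1)}\big)\,f_i\big(x^{(2a)}\big).$$
Thus $f_i$ is homogeneous of degree $2^i$ on $12^i$ variables. For a power of two $\Delta$, let $P_{\Delta,\kappa}$ be the sum of $\kappa$ copies of $f_{\log\Delta}$ on disjoint variables. It has at most $\kappa\Delta^4$ variables.

The next lemma is an instance of the multiplication-rank method of Li [Li26], which builds on [CHLLTV26] and also uses a sum/product recursion. We need this particular recursive form, so we include a proof in Appendix A.

**Lemma 4.5.** *If $\deg q<\Delta$, then $P_{\Delta,\kappa}+q$ has bias at most $2^{-\kappa}$ on a uniform input.*

**Corollary 4.6.** *Let $g$ be computed by a decision tree of depth $T$ whose queries and leaf labels are polynomials of degree less than $\Delta$. Then $P_{\Delta,\kappa}+g$ has bias at most $2^{T-\kappa}$.*

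*Proof.* The indicator of a leaf is a product of factors $(1+(-1)^{q})/2$ with $\deg q<\Delta$. It is therefore an average of functions $(-1)^{q'}$ with $\deg q'<\Delta$. By Lemma 4.5, each of the at most $2^T$ leaves contributes at most $2^{-\kappa}$ in absolute value. ∎

## 5 Proof of Theorem 1

**Theorem 5.1** (Theorem 1, restated). *There is a constant $C$ for which the following holds. Let $n\ge4$, let $d,m\ge1$, and put $\lambda=dm\log n$. Suppose that $k\le n$ and*
$$\log k\ge C(\log n)^{1/3}(\log\lambda)^{2/3}.$$
*Then there is a function $\mathsf{Ext}\colon\{0,1\}^n\to\{0,1\}^m$, computable in time $\mathrm{poly}(n)$, that is an extractor with error $k^{-1/C}$ for depth-$d$ sources $X$ with $H_2(X)\ge k$.*

We take $C$ sufficiently large throughout. The implicit constants below do not depend on it.

### 5.1 Construction

**Parameters.** Let $G$ be the largest power of two with $G^{26}\le k$. Set
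$$A=\big\lceil\sqrt{\log n/\log G}\,\big\rceil,\qquad L=A^2,\qquad m'=m\lceil\log n\rceil .$$
Then $n\le G^L\le n^4$.

Apply Theorem 3.5 with $N_0=G^{2L+2}\le n^{10}$ to obtain $\mathsf{Res}$ on $N=\mathrm{poly}(n)$ bits. By Theorem 3.4, there is $t=\lambda^{O(1)}$ such that $t$-wise independence fools, with error $2^{-m'}/n$, every AND of $m'$ restrictions of $\mathsf{Res}$ or of its negation.

Let $\tau$ be the least power of two satisfying
$$\tau\ge\max\{64,\ d,\ m',\ tL,\ 4\log(Nm'L)\}.\tag{5.1}$$
Then $\tau=\lambda^{O(1)}$. Since $A\le2\sqrt{\log n/\log G}$, the hypothesis on $k$ gives
$$\tau^{64A}\le G.\tag{5.2}$$
Set $J=\tau^{34A}$, so that $\log J\le\log n\le\tau$.

**Scales.** For each *scale* $j\in[L]$, write $L-j=Ax_j+y_j$ with $0\le x_j,y_j<A$, and set
$$\Delta_j=\tau^{2x_j+2},\qquad\kappa_j=\tau^{20+12y_j}.$$
The tapes of scale $j$ have slot length $\ell_j$ equal to the number of variables of $P_{\Delta_j,\kappa_j}$. Hence $\ell_j\le\tau^{28A}$, and two bounds follow.

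First, every reader reads at most
$$\tau^{17}+\tau^2\ell_j\le\tau^{31A}\le J/(2\tau^2)\tag{5.3}$$
bits. Second, a tape has at most $J(\tau^{15}+\ell_j)\le\tau^{63A}$ bits. By (5.2), the tapes of all $L$ scales together have at most $G$ positions.

**Buckets.** Identify $[n]$ with a subset of the field $\mathbb K$ of size $G^{L+1}$. To each position $a$ of the tape of scale $j$, assign a set $I_{j,a}\subseteq\mathbb K$ of size $G^{j-1}$. Choose these sets pairwise disjoint, which is possible because their sizes sum to at most $G^L$.

The $N_0$ affine maps $h\colon\mathbb K\to\mathbb K$ form a pairwise independent family. The *bucket* $(j,a)$ of $h$ is $\{i\in[n]:h(i)\in I_{j,a}\}$. Assign the maps cyclically to the *rows* $s\in[N]$, writing $h_s$ for the map of row $s$. Each map is used at most $2N/N_0$ times.

**Execution.** Give distinct names to the triples $(s,c,j)\in[N]\times[m']\times[L]$. There are enough names by (5.1). On input $X\in\{0,1\}^n$, the extractor performs the following steps.

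1. *Hashing.* For each row $s$ and scale $j$, form the tape whose $a$-th bit is the XOR of $X$ over the bucket $(j,a)$ of $h_s$.
2. *Reading.* For each $c\in[m']$, run the reader named $(s,c,j)$ on this tape. Let $Y_{s,c,j}$ be the sum of $P_{\Delta_j,\kappa_j}$ over its final slots.
3. *Combining scales.* Set $Y_{s,c}=\bigoplus_{j}Y_{s,c,j}$.
4. *Combining rows.* Set $O_c=\mathsf{Res}(Y_{1,c},\dots,Y_{N,c})$.
5. *Output.* Split $O_1,\dots,O_{m'}$ into $m$ groups of $\lceil\log n\rceil$ bits, and output the XOR of each group.

The last step removes the constant bias of $\mathsf{Res}$, as in [IMV23]. There are $\mathrm{poly}(n)$ readers and each tape has at most $n$ bits, so the running time is $\mathrm{poly}(n)$.

### 5.2 Analysis

Set $\gamma=G^{-12}$. By (5.1) and (5.2), we have $2^{12}d\log n\le\tau^4\le G$. Lemma 4.2 therefore applies with $\varepsilon=1/G$. At a cost of $1/G+1/n$ in the error, we assume from now on that $X$ is a depth-$d$ $\gamma$-daisy. Let $S$ be its set of non-constant outputs.

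For a random $h$, the expected number of elements of $S$ in a bucket of scale $j$ is $\mu_j=|S|G^{j-L-2}$. Since $G^{12}\le|S|\le G^L$, we have $\mu_1\le1$ and $\mu_L\ge G^{10}$. So there is a scale $j^*$ with
$$G^3\le\mu<G^4,\qquad\text{where }\mu:=\mu_{j^*}.$$
Call a scale, bucket or reader *near* if its scale is at most $j^*$, and *far* otherwise.

A map $h$ is *good* if it satisfies the following conditions.

1. Every bucket of scale $j^*$ contains at least $\mu/2$ elements of $S$, and every near bucket contains at most $2\mu$.
2. All elements of $S$ in near buckets are literals.
3. These literals are on pairwise distinct variables.

A row is good if its map is good.

**Claim 5.2.** *At most $12N/G^2$ rows are not good.*

*Proof.* Choose $h$ at random. By pairwise independence, the number of elements of $S$ in a near bucket has mean $\mu_j\le\mu$ and variance at most $\mu$. There are at most $G$ buckets. By Chebyshev's inequality, condition 1 fails with probability at most $G\cdot4/\mu\le4/G^2$.

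Let $\delta$ be the probability that a given coordinate lands in some near bucket. Then $\delta|S|\le G\mu\le G^5$. Condition 2 fails with probability at most $\gamma|S|\delta\le G^{-7}$.

At most $\gamma|S|^2$ pairs of literals share a variable. So condition 3 fails with probability at most $\gamma|S|^2\delta^2\le G^{-2}$.

The total is at most $6/G^2$, and passing from maps to rows loses a factor of at most two. ∎

The main step is the following claim.

**Claim 5.3.** *Let $\mathcal T$ be a nonempty set of at most $t$ pairs $(s,c)$ whose rows are good. Then $\bigoplus_{(s,c)\in\mathcal T}Y_{s,c}$ has bias at most $2^{-\tau^2/2}$.*

This sum involves at most $tL\le\tau$ readers. Pick any $(s_0,c_0)\in\mathcal T$. We call $(s_0,c_0,j^*)$ the leader, and all other near readers in the sum the followers. Write $\Delta=\Delta_{j^*}$ and $\kappa=\kappa_{j^*}$. The next two subsections prove the claim.

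### 5.3 The near readers

In a good row, each bit of a near tape is a constant plus the sum of a set of at most $2\mu$ seed variables. For the leader's tape, these sets $V_a$ are pairwise disjoint and have size at least $\mu/2$.

**Claim 5.4.** *There are representatives $v_a\in V_a$ such that each bit of each follower's tape involves at most $\tau$ representatives.*

*Proof.* Choose the $v_a$ uniformly and independently. Consider a bit of a follower's tape, with variable set $V$. The number of representatives in $V$ is a sum of independent indicators, with mean
$$\sum_a\frac{|V\cap V_a|}{|V_a|}\le\frac{2\mu}{\mu/2}=4 .$$
It reaches $\tau$ with probability at most $4^\tau/\tau!\le(4e/\tau)^\tau$. There are at most $\tau G\le\tau2^{\tau/4}$ such bits. Since $\tau\ge64$, the union bound is less than $1$. ∎

Fix all seed variables other than the representatives, in any way. It suffices to bound the bias under each such fixing.

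The leader's tape $z$ is now the string of representatives, up to fixed negations, and so it is uniform. Every bit of $X$ is a polynomial of degree at most $d$ in $z$. Hence so is every bit of every tape.

By Claim 5.4 and (5.3), Lemma 4.4 applies. Except with probability $\tau^42^{-\tau^2}$, the string $z$ lies in a subcube whose free coordinates $u$ form one final slot of the leader. On this subcube, the followers' outputs and the leader's other final slots are constant. The sum of the outputs of all near readers is therefore
$$P_{\Delta,\kappa}(u)+\text{constant}.\tag{5.4}$$

### 5.4 The far readers

Fix such a subcube, and let $g(u)$ be the sum of the outputs of the far readers. We compute $g$ by a decision tree of the kind allowed in Corollary 4.6.

The tree first simulates rounds $1,\dots,B$ of every far reader. This takes at most $\tau\cdot\tau^{17}$ queries to tape bits, each of degree at most $d<\Delta$. The positions of all their final slots are then known.

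If $j>j^*$, then $(x_j,y_j)$ is lexicographically smaller than $(x_{j^*},y_{j^*})$. So each far reader falls into one of two cases.

**Smaller degree: $x_j<x_{j^*}$.** The reader's output is now a fixed polynomial in $u$ of degree at most $d\Delta_j\le d\Delta/\tau^2<\Delta$. We add it to the leaf label.

**Equal degree and smaller length: $x_j=x_{j^*}$ and $y_j<y_{j^*}$.** Here $\Delta_j=\Delta$ and $\kappa_j\le\kappa/\tau^{12}$. Unrolling $2\log\tau$ levels of the recursion expresses $f_{\log\Delta}$ as a function of $12^{2\log\tau}\le\tau^8$ copies of $f_{\log(\Delta/\tau^2)}$. Applied to tape bits, each copy has degree at most $d\Delta/\tau^2<\Delta$ in $u$. The tree queries all these copies in each of the reader's final slots, which determines its output.

There are at most $\tau$ readers in the second case, each with at most $\tau^2$ final slots. Together they need at most
$$\tau\cdot\tau^2\cdot\frac{\kappa}{\tau^{12}}\cdot\tau^8=\frac\kappa\tau$$
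queries.

*Proof of Claim 5.3.* Since $\kappa\ge\tau^{20}$, the tree has depth at most $\tau^{18}+\kappa/\tau\le\kappa/2$. By (5.4) and Corollary 4.6, the bias on the subcube is at most $2^{-\kappa/2}$. The overall bias is therefore at most $\tau^42^{-\tau^2}+2^{-\kappa/2}\le2^{-\tau^2/2}$. ∎

### 5.5 Concluding the proof

By (5.1), we have $2^{-\tau^2/2}\le(Nm')^{-(t+1)}$. Claim 5.3 and Theorem 3.3 show that the bits $Y_{s,c}$ in good rows are $1/n$-close to being $t$-wise independent.

For $o\in\{0,1\}^{m'}$, let $\mathcal E_o$ be the event that, for every $c$, the bits in good rows force $O_c=o_c$. These events are disjoint.

Since $\mathsf{Res}$ is monotone, it is forced to $1$ exactly when it outputs $1$ with all remaining bits set to $0$. The symmetric statement holds for forcing to $0$. So $\mathcal E_o$ is an AND of $m'$ restrictions of $\mathsf{Res}$ or of its negation, and $t$-wise independence fools it with error $2^{-m'}/n$.

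Let $q_o$ be the probability of $\mathcal E_o$ when all the $Y_{s,c}$ are uniform and independent, and let $\mathcal D$ be the distribution of $O$ in that case. Then $q_o\le\mathcal D(o)$. By Claim 5.2 and Theorem 3.5,
$$\sum_oq_o\ge1-O\big(m'\log^2N/G^2\big)\ge1-1/G .$$
For the actual source, $\Pr[O=o]\ge\Pr[\mathcal E_o]$. It follows that
$$\sum_o\min\{\Pr[O=o],\mathcal D(o)\}\ \ge\ \sum_o\Big(q_o-\frac{2^{-m'}}n\Big)-\frac1n\ \ge\ 1-\frac1G-\frac2n .$$
Thus $O$ is $(1/G+2/n)$-close to $\mathcal D$.

Under $\mathcal D$, the bits $O_c$ are independent and have bias at most $1/2$. The $m$ output bits are then independent and have bias at most $1/n$.

Adding the error of the daisy lemma, the total error is at most
$$2/G+(m+3)/n\le3/G\le k^{-1/C}.$$
This proves Theorem 5.1. ∎

## 6 Applications

### 6.1 Constant-depth circuits

**Corollary 6.1.** *There is a constant $C'$ for which the following holds. Let $M\ge n\ge4$ and $D,m\ge1$. Suppose that $k\le n$ and*
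$$\log k\ge C'\Big((\log n)^{1/3}\big(\log(m\log M)\big)^{2/3}+D\log\log M\Big).$$
*Then there is an extractor with $m$ output bits and error $k^{-1/C'}$, computable in time $\mathrm{poly}(n)$, for $n$-bit sources of min-entropy $k$ sampled by AND/OR/NOT circuits of size $M$ and depth $D$.*

*Proof.* Let $d=\lceil2\log M\rceil$ and $p=(10d)^{-D}$. For large $C'$, the hypothesis gives
$$pk/4-2d\ge\sqrt k.\tag{6.1}$$
Apply a $p$-random restriction to the sampler. By Theorem 3.2 and Lemma 3.1, except with probability $1/n+2^{-\sqrt k}$, the result is a depth-$d$ source with $H_2\ge pk/4$.

Since $dm\log n\le(m\log M)^{O(1)}$, Theorem 5.1 applies with depth $d$ and entropy $\sqrt k$. Its extractor has total error at most $k^{-1/(2C)}+1/n+2^{-\sqrt k}\le k^{-1/C'}$. ∎

For quasipolynomial $M$, the bound of Theorem 2 holds even for depth $D\le(\log n/\log\log n)^{1/3}$.

### 6.2 Local sources

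**Corollary 6.2.** *There is a constant $C''$ such that, for every $\delta=\delta(n)\ge\log\log n/\log n$, there is a polynomial-time one-bit extractor for $n^\delta$-local sources of min-entropy $k\ge n^{C''\delta^{2/3}}$, with error $k^{-\Omega(1)}$.*

*Proof.* Such a source has depth at most $n^\delta$. Apply Theorem 5.1 with $m=1$, noting that $\log\lambda\le2\delta\log n$. ∎

### 6.3 Generating labelled examples

**Corollary 6.3.** *Let $f$ be the extractor of Corollary 6.1 with $m=1$. Suppose that $(X,b)\in\{0,1\}^n\times\{0,1\}$ is sampled by a circuit of size $M$ and depth $D$, and that $X$ has min-entropy at least $k$. Then $\Pr[b=f(X)]\le1/2+k^{-1/C'}$.*

*Proof.* Apply the restriction from the proof of Corollary 6.1. Outside the same exceptional event, $X$ becomes a depth-$d$ source with $H_2\ge pk/4$, and $b$ becomes a decision tree of depth at most $d$.

Condition on a leaf of this tree. This fixes $b$ and at most $d$ seed bits, so it multiplies $\mathrm{cp}(X)$ by at most $2^{2d}$. By (6.1), $X$ is still a depth-$d$ source with $H_2\ge\sqrt k$. Hence $f(X)$ is $k^{-1/(2C)}$-close to uniform on every leaf, and the error is bounded as before. ∎

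## A Deferred proofs

*Proof of Lemma 3.1.* Two independent completions $u,u'$ of a $p$-random restriction are uniform and $(1-p)$-correlated. By the small-set expansion theorem [O'D14, Chapter 9], both lie in a given set of density $\alpha$ with probability at most $\alpha^{2/(2-p)}\le\alpha^{1+p/2}$.

Apply this to the fibres of $F$, whose densities we denote by $\alpha_x$. Jensen's inequality gives
$$\mathbb E_\rho\,\mathrm{cp}(F|_\rho)\le\sum_x\alpha_x^{1+p/2}\le\Big(\sum_x\alpha_x^2\Big)^{p/2}\le2^{-pk/2}.$$
The lemma follows by Markov's inequality. ∎

*Proof of Lemma 4.5.* We follow [Li26]. Let $f$ be a homogeneous multilinear polynomial of positive degree on $\ell$ variables. Multiplication by $f$ is a square-zero operator on
$$\Lambda=\mathbb F_2[x_1,\dots,x_\ell]/(x_1^2,\dots,x_\ell^2).$$
Let $\theta(f)$ be its rank divided by $2^\ell$, and put $\eta(f)=1-2\theta(f)$. We use three facts.

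**(a)** *If $\deg q<\deg f$, then $f+q$ has bias at most $\eta(f)$.*

Let $g$ be $f+q$ or $f+q+1$. On the space of Boolean functions, multiplication by $g$ has rank $|g^{-1}(1)|$. Choose $\theta(f)2^\ell$ monomials $\psi$ whose products $f\psi$ are linearly independent in $\Lambda$. These products are the top-degree parts of the functions $g\psi$, which are therefore linearly independent too. Hence $f+q$ takes each value on at least a $\theta(f)$ fraction of the inputs.

**(b)** *On disjoint variables, $\theta(ff')=\theta(f)\theta(f')$.*

The operator for $ff'$ is the tensor product of the operators for $f$ and $f'$.

**(c)** *On disjoint variables and for equal degrees, $\eta(f+f')=\eta(f)\eta(f')$.*

A square-zero operator is a direct sum of two-dimensional blocks of rank one and one-dimensional zero blocks. The zero blocks make up an $\eta$ fraction of the dimension. If $T$ and $T'$ are the operators for $f$ and $f'$, then the operator for $f+f'$ is $T\otimes I+I\otimes T'$. On the tensor product of two blocks, its rank is half the dimension, unless both are zero blocks, in which case it vanishes.

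Now $\theta(f_0)=1/2$. If $\theta(f_i)\ge1/4$, then by (b) a product of two copies of $f_i$ has $\eta\le7/8$. By (c), $\eta(f_{i+1})\le(7/8)^6<1/2$, and so $\theta(f_{i+1})\ge1/4$. By induction, $\eta(f_i)\le1/2$ for all $i$. Applying (c) again gives $\eta(P_{\Delta,\kappa})\le2^{-\kappa}$, and (a) completes the proof. ∎
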